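\documentclass[reqno,oneside]{amsart}
\usepackage{amssymb}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{rec}[thm]{Recollection}
\newtheorem{cnstr}[thm]{Construction}
\newtheorem{exm}[thm]{Example}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem*{ntn}{Notation}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\TC}{\mathrm{TC}}
\newcommand{\TR}{\mathrm{TR}}
\newcommand{\Perf}{\mathrm{Perf}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Tot}{\mathrm{Tot}}
\newcommand{\fib}{\mathrm{fib}}
\newcommand{\tr}{\mathrm{tr}}
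\newcommand{\triv}{\mathrm{triv}}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title[The telescope conjecture for $K$-theory of oriented rings]{The telescope conjecture for the algebraic $K$-theory of complex oriented rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the algebraic $K$-theory of a complex orientable $\E_2$-ring, and of any stable $\infty$-category linear over one, satisfies the telescope conjecture at all heights and primes. As an application, we show for every ring spectrum $R$ and every $n\geq 2$ that the conjecture holds for $K(R)$ at height $n$ exactly when $T(n)$-local $K$-theory satisfies descent along $R\to R\otimes MU$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

At a fixed prime $p$, there are two ways to extract the height $n$ part of a spectrum. Localization at a telescope $T(n)$ records its $v_n$-periodic homotopy groups. Localization at Morava $K$-theory $K(n)$ records what can be seen using formal groups of height $n$, and is far easier to compute. Ravenel's telescope conjecture predicted that the two agree. This is true at height $1$ by work of Mahowald and Miller \cite{Mah,Mil}, and it is true at every height for modules over complex cobordism $MU$.

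This paper studies how the two localizations compare on algebraic $K$-theory. The comparison matters in both directions. The purity and descent theorems for $K$-theory \cite{LMMT,CMNN1,CMNN2} are naturally $T(n)$-local, while computations by Lubin--Tate theory are $K(n)$-local. Moreover, $K$-theory is the source of the counterexamples to Ravenel's conjecture found by Burklund, Hahn, Levy and Schlank:

\begin{thm}[Theorem A, \cite{BHLS}]\label{thm:BHLS}
For every $p$ and $n\geq 1$, there is an $\E_3$-$MU$-algebra form of $BP\langle n\rangle$ with an action of $\Z$ by $\E_1$-ring automorphisms such that $L_{T(n+1)}K(BP\langle n\rangle^{h\Z})$ is not $K(n+1)$-local.
\end{thm}

\begin{rmk}
We say that a spectrum $X$ \emph{satisfies the telescope conjecture at height $n$} if the map $L_{T(n)}X\to L_{K(n)}X$ is an equivalence. If this holds at every height, then $L_n^fX\to L_nX$ is an equivalence for every $n$ (Lemma \ref{lem:test}).
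\end{rmk}

On the positive side, the telescope conjecture has been verified for the $K$-theory of several individual rings. Hahn, Raksit and Wilson treated $\TC$ of the Adams summand \cite{HRW}. Angelini-Knoll, Hahn and Wilson treated Morava $K$-theory \cite{AKHW}, and most recently Angelini-Knoll treated $BP\langle n\rangle$ \cite{AK}. These results rest on computations of syntomic cohomology, and each ring involved is an $MU$-algebra. This raises the question of whether an orientation is by itself enough. The answer is not formal, because $K$-theory destroys orientations: already in $K(\Z)$ the class $\eta$ is nonzero. We show:

\begin{thmx}\label{thm:A}
Let $R$ be a complex orientable $\E_2$-ring, and let $\C$ be a small, idempotent complete, stable, $R$-linear $\infty$-category, such as the perfect modules over an $\E_1$-$R$-algebra. Then for every prime $p$ and every $n\geq 1$, the maps
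\[
L_{T(n)}K(\C)\to L_{K(n)}K(\C)\qquad\text{and}\qquad L_n^fK(\C)\to L_nK(\C)
\]
are equivalences.
\end{thmx}

\begin{thmx}\label{thm:B}
Let $R$ be any $\E_1$-ring and let $n\geq 2$. Then the natural map
\[
L_{T(n)}K(R)\to \Tot\, L_{T(n)}K(R\otimes MU^{\otimes \bullet+1})
\]
is $K(n)$-localization. In particular, it is an equivalence if and only if $K(R)$ satisfies the telescope conjecture at height $n$.
\end{thmx}

Theorem \ref{thm:A} contains the positive results just mentioned, and it requires no finiteness, regularity or connectivity hypothesis. To our knowledge it was not known for $K(MU)$ or $K(BP)$. Its hypotheses are sharp in two respects. Theorem \ref{thm:BHLS} shows that the orientation cannot be dropped, and we show in Proposition \ref{prop:sharp} that $\E_2$ cannot be weakened to $\E_1$.

Theorem \ref{thm:B} explains the shape of the known counterexamples. The proof of Theorem \ref{thm:BHLS} exhibits a failure of descent along a cyclotomic tower, for which $K(n+1)$-local descent had been proved in \cite{BMCSY}. Theorem \ref{thm:B} says that for every ring spectrum, a failure of the telescope conjecture in $K$-theory is a failure of descent, and that one cover suffices to detect it.

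\subsection{Outline of methods}

We borrow the equivariant augmentation of $\THH$ from Yuan's method for detecting chromatic redshift \cite{Yuan}. After passing to connective covers, he uses the universal property of $\THH$ to map $\THH(R)$ equivariantly to a ring $B$ with circle action. This gives a ring map $K(R)\to B^{hS^1}$, and a single well-chosen $B$ shows that $K(R)$ is not $T(n)$-acyclic. To reach Lubin--Tate theories, he constructs a map out of them after an \'etale extension.

The telescope conjecture for $K(R)$ is an acyclicity statement: it says that $Z(n)\otimes K(R)=0$ for a certain spectrum $Z(n)$. Mapping out to a single target can only disprove such a statement. We use finitely many targets at once, chosen so that $\THH(R)$ can be rebuilt from them. Call a spectrum \emph{even} if its odd homotopy groups vanish. The basic case is the following:

\begin{thmx}\label{thm:C}
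Let $h\geq 1$, let $E_h$ be the Lubin--Tate theory of a height $h$ formal group over $\F_p$, and let $e$ be its connective cover. Then $\THH(e)^\wedge_p$ has a finite $S^1$-equivariant filtration whose layers are desuspensions of bounded below even spectra. Consequently, $K(E_h)$ satisfies the telescope conjecture at every height.
\end{thmx}

We will move between rings using the following fact.

\begin{rmk}\label{rmk:module}
A module $M$ over a ring spectrum $T$ is a retract of $T\otimes M$. So if $Z\otimes T=0$, then $Z\otimes M=0$. In particular, the telescope conjecture at a given height passes from a ring to its modules and to any ring receiving a map from it.
\end{rmk}

The proof of Theorem \ref{thm:A} then runs as follows.

\begin{enumerate}
\item The telescope conjecture holds for $K(R)$ if and only if it holds for $\THH(\tau_{\geq 0}R)^{hS^1}$ (Proposition \ref{prop:trace}). It also holds for all even spectra (Lemma \ref{lem:even}).
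\item We resolve $\THH(e)$ by even spectra, using the equivariant augmentations of finitely many polynomial rings. This proves Theorem \ref{thm:C} (Section \ref{sec:C}).
\item The $K(h)$-localization of periodic complex cobordism receives a map from $E_h$ after an infinite tower of finite \'etale extensions and a completion.
\item The telescope conjecture descends through any such tower, because $\TR$ of the base splits off $\TR$ of each stage (Lemma \ref{lem:etale}). No bound on Krull dimension is needed, which is essential for $MU$.
\item Purity assembles the cases $h=n-1$ and $h=n$ into the statement for $K(MU)$ at height $n$. Remark \ref{rmk:module} gives the rest (Section \ref{sec:A}).
\end{enumerate}

Theorem \ref{thm:B} follows in Section \ref{sec:B} from Theorem \ref{thm:A} and the equivariant augmentation of $\THH(MU)$. Section \ref{sec:ex} gives examples and the sharpness statement.

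\subsection{Credits and conventions}

Besides \cite{Yuan}, we borrow several ideas. Working relative to a spherical polynomial ring goes back to \cite{BMS,KN,LW}, and the use of polynomial $\E_2$-rings at higher height is from \cite{HW}. The principle that a finite resolution by even objects implies the telescope conjecture underlies \cite{HRW,AKHW,AK}. The last assertion of Theorem \ref{thm:C} is close to the result of \cite{AK}, although our proof is independent of it. Step (4) is in the spirit of the \'etale descent theorems of \cite{GH,CM}. Descent along $\Sph\to MU$ for the unlocalized $K$-theory of connective rings is due to Dundas and Rognes \cite{DR}.

Throughout, $K$ denotes nonconnective $K$-theory. We use freely that $K$-theory and the cyclotomic trace are lax symmetric monoidal \cite{BGT}.

\section{Recollections on telescopes and traces}

This section reduces the telescope conjecture for $K$-theory to a question about $\THH$. The arguments are standard.

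\subsection{A test object for the telescope conjecture}

\begin{cnstr}
Let $n\geq 1$, let $V$ be a finite $p$-local spectrum of type $n$, and let $T(n)$ be the telescope of a $v_n$-self map of $V$. Define
\[
Z(n)=\fib\big(T(n)\to L_nT(n)\big).
\]
Since $L_n$ is smashing, $Z(n)\simeq T(n)\otimes \fib(\Sph\to L_n\Sph)$. Hence $Z(n)\otimes -$ inverts $T(n)$-equivalences, and in particular it does not see $p$-completion.
\end{cnstr}

\begin{lem}\label{lem:test}
A spectrum $X$ satisfies the telescope conjecture at height $n$ if and only if $Z(n)\otimes X=0$. If this holds at heights $1,\dots,n$, then $L_n^fX\to L_nX$ is an equivalence.
\end{lem}

\begin{proof}
Both $L_{T(n)}X$ and $L_{K(n)}X$ are $T(n)$-local, so the map between them is an equivalence if and only if it is one after tensoring with $V$. It then becomes $T(n)\otimes X\to L_nT(n)\otimes X$, whose fiber is $Z(n)\otimes X$.

The fiber of $L_n^fX\to L_nX$ is $L_n^f$-local and rationally trivial. Its tensor product with $T(i)$ is $Z(i)\otimes X$ for $1\leq i\leq n$. This gives the second claim.
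\end{proof}

\begin{rec}\label{rec:known}
We have $Z(1)=0$ by \cite{Mah,Mil}, and $Z(n)\otimes MU=0$ for all $n$ by \cite[Corollary 1.10]{Hov}. In particular, $M\to L_{K(n)}M$ is a $T(n)$-equivalence for every $MU$-module $M$.
\end{rec}

\begin{lem}\label{lem:even}
If $X$ is an even spectrum, then $Z(n)\otimes X=0$ for all $n\geq 1$.
\end{lem}

\begin{proof}
Since $MU$ has only even cells, every map $\Sigma^{2k}\Sph\to X$ extends over $\Sigma^{2k}MU$. So there is a map $F\to X$, surjective on homotopy groups, with $F$ a sum of even suspensions of $MU$. Its fiber is even. Thus the map from $X$ to the cofiber $X_1$ is zero on homotopy groups, is a $Z(n)$-equivalence, and has as target a suspension of an even spectrum. Iterating gives a sequence of $Z(n)$-equivalences $X\to X_1\to X_2\to\cdots$ whose colimit is zero.
\end{proof}

\subsection{Purity and the trace}

\begin{thm}[Land--Mathew--Meier--Tamme \cite{LMMT}, Clausen--Mathew--Naumann--Noel \cite{CMNN2}]\label{thm:purity}
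Let $n\geq 2$.
\begin{enumerate}
\item If a map of $\E_1$-rings is a $T(n-1)\oplus T(n)$-equivalence, then it induces a $T(n)$-equivalence on $K$-theory.
\item For any $\E_1$-ring $R$, the maps $K(R)\leftarrow K(\tau_{\geq 0}R)\to \TC(\tau_{\geq 0}R)$ are $T(n)$-equivalences.
\end{enumerate}
\end{thm}

\begin{rec}\label{rec:TC}
For a bounded below cyclotomic spectrum $X$, there are natural fiber sequences after $p$-completion \cite[\S II.4]{NS}:
\[
\TC(X)\to X^{hS^1}\xrightarrow{\varphi-\mathrm{can}}X^{tS^1},
\qquad
\TC(X)\to \TR(X)\xrightarrow{F-1}\TR(X).
\]
Here $\TR=\lim_m\TR^m$ is the $p$-typical limit along the restriction maps. The functors $\TC$ and $\TR^m$ are lax symmetric monoidal, compatibly with the maps between them. For a connective $\E_\infty$-ring $r$, Hesselholt and Madsen \cite[Theorem F]{HM} identify $\pi_0\TR^m(r)$ with the ring of Witt vectors $W_m(\pi_0r)$.
\end{rec}

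\begin{rec}\label{rec:aug}
If $B$ is an $\E_\infty$-ring with circle action, then the identity of $B$ extends to an equivariant $\E_\infty$-map $\THH(B)\to B$. The same holds for graded $\E_\infty$-rings. When the action is trivial, we call this map the \emph{augmentation}. Composing with the trace gives the ring map
\[
K(B)\to \THH(B)^{hS^1}\to B^{hS^1}
\]
used in \cite[\S 3]{Yuan}.
\end{rec}

The trace loses no information about our question:

\begin{prop}\label{prop:trace}
Let $n\geq 2$, and let $R$ be an $\E_\infty$-ring with connective cover $r$. If one of the spectra
\[
K(R),\qquad K(r),\qquad \THH(r)^{hS^1},\qquad \TR(r)
\]
is $Z(n)$-acyclic, then all of them are.
\end{prop}

\begin{proof}
By Theorem \ref{thm:purity}, the spectra $K(R)$, $K(r)$ and $\TC(r)$ are $T(n)$-equivalent. If they are acyclic, then so are $\THH(r)^{hS^1}$ and $\TR(r)$, which are rings under $K(r)$. Conversely, if $\THH(r)^{hS^1}$ is acyclic, then so is its module $\THH(r)^{tS^1}$, and the first sequence of Recollection \ref{rec:TC} shows that $\TC(r)$ is acyclic. If $\TR(r)$ is acyclic, use the second sequence.
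\end{proof}

\section{Proof of Theorem \ref{thm:C}}\label{sec:C}

Fix $h\geq 1$ and write
\[
\pi_*e=\Z_p[[u_1,\dots,u_{h-1}]][u],\qquad |u|=2,\qquad Y=\THH(e).
\]
We will use one polynomial ring for each of the parameters $p,u_1,\dots,u_{h-1},u$.

\begin{exm}
The model for the argument is the case of $\Z_p$, with the single parameter $p$. The map $\Sph[x]\to \Z_p$ sending $x$ to $p$ gives an equivariant map from $\THH(\Z_p)$ to the relative theory $\THH(\Z_p/\Sph[x])$. After $p$-completion the target is even, since modulo $x$ it is $\THH(\F_p)$ \cite{BMS,KN}. The cofiber is even for the same reason. So $\THH(\Z_p)^\wedge_p$ is the fiber of a map between two even spectra.
\end{exm}

\subsection{The resolution}

\begin{cnstr}\label{cnstr:P}
For $0\leq i\leq h$, let $P_i=\Sph[x_i]$ be the free graded $\E_1$-ring on a class $x_i$ of weight $1$, with $|x_i|=0$ for $i<h$ and $|x_h|=2$. For $i<h$ this is the graded $\E_\infty$-ring $\Sph[\mathbb{N}]$, and $P_h$ has the graded $\E_2$-structure constructed in \cite{Rot}.

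Each $P_i$ is obtained from the free graded $\E_2$-ring on $x_i$ by attaching $\E_2$-cells of even dimension; see \cite[\S 5.4]{Rot}, \cite[\S 4]{HW} and \cite[\S 3]{ABM}. Hence any class of the appropriate degree in an even $\E_2$-ring is the image of $x_i$ under an $\E_2$-map from $P_i$, and similarly in the graded setting.

Choose $\E_2$-maps $P_i\to e$ sending $x_0,x_1,\dots,x_{h-1},x_h$ to $p,u_1,\dots,u_{h-1},u$. Since $e$ is $\E_\infty$, they multiply to an $\E_2$-map
\[
P=P_0\otimes\cdots\otimes P_h\to e.
\]
Put $A_i=\THH(P_i)$ and $A=\THH(P)=\bigotimes_i A_i$. We obtain an equivariant map of $\E_1$-rings $A\to Y$. We grade $P$ and $A$ by total weight. Projection to weight zero gives an $\E_2$-map $P\to\Sph$, and hence an $\E_1$-map $A\to \Sph$.
\end{cnstr}

\begin{lem}\label{lem:fiber}
There is an equivalence $Y\otimes_A\Sph\simeq \THH(\F_p)$. In particular, this spectrum is even.
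\end{lem}

\begin{proof}
The relative tensor product $e\otimes_P\Sph$ is the realization of a bar construction in $\E_1$-rings. Its underlying spectrum is $e/(p,u_1,\dots,u_{h-1},u)$, so it is the ring $\F_p$. The functor $\THH$ is symmetric monoidal and preserves geometric realizations, which gives the equivalence. Evenness is B\"okstedt's theorem \cite[\S IV.4]{NS}.
\end{proof}

\begin{cnstr}\label{cnstr:N}
For $i<h$, put $N_i=P_i$. Let
\[
N_h=MU[x_h]=\bigoplus_{m\geq 0}\Sigma^{2m}MU
\]
be the graded $\E_\infty$-ring given by the Thom spectrum over $\mathbb{N}\times BU$. Choose a graded $\E_2$-map $P_h\to N_h$ preserving $x_h$.

Each $N_i$ is a graded $\E_\infty$-ring, which we give the trivial circle action. Recollection \ref{rec:aug} provides equivariant maps of graded $\E_1$-rings
\[
A_i=\THH(P_i)\to \THH(N_i)\to N_i .
\]
Let $Q_i$ be the cofiber of $A_i\to N_i$, formed in graded equivariant left $A_i$-modules. For $S\subseteq\{0,\dots,h\}$, set
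\[
N_S=\bigotimes_{i\notin S}N_i\otimes\bigotimes_{i\in S}Q_i,\qquad M_S=Y\otimes_A N_S .
\]
Tensoring together the fiber sequences $A_i\to N_i\to Q_i$ gives a finite filtration of $A$, as an equivariant left $A$-module, with layers $\Sigma^{-|S|}N_S$. Therefore $Y$ has a finite equivariant filtration with layers $\Sigma^{-|S|}M_S$.
\end{cnstr}

\subsection{Evenness of the layers}

It remains to show that $(M_S)^\wedge_p$ is even. The circle action plays no role in this, and we ignore it.

The ring $A'=\bigotimes_{i<h}A_i$ is $\E_\infty$, and $A=A'\otimes A_h$ is an $A'$-algebra. So each $M_S$ is an $A'$-module. Write $\bx$ for the sequence $x_0,\dots,x_{h-1}$ in $\pi_0A'$, and $M/\bx$ for the iterated cofiber of these elements on an $A'$-module $M$.

\begin{lem}\label{lem:modx}
The spectrum $M_S/\bx$ is even, and its homotopy groups are finite $p$-groups.
\end{lem}

\begin{proof}
The integral homology of $A_i$ is the Hochschild homology of $\Z[x_i]$. It is free over $\Z[x_i]$ on $1$ and a class $dx_i$ of weight $1$ and degree $|x_i|+1$. Since $N_i$ has even homology, the map $A_i\to N_i$ kills the odd classes.

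For $i<h$, it follows that $H_*Q_i$ is free over $\Z[x_i]$ on one class of degree $2$ and weight $1$. So $N_i/x_i$ and $Q_i/x_i$ are even-dimensional spheres, each concentrated in a single weight.

For $i=h$, the map in weight $m$ sends $x_h^m$ to the bottom class of $\Sigma^{2m}MU$. So the weight $m$ parts of $N_h$ and $Q_h$ are $2m$-connective, and have free homology of finite type concentrated in even degrees.

Put $\bar N=N_S/\bx$. We conclude that each weight piece $\bar N(w)$ is a connective spectrum of finite type with only even cells, and that the connectivity of $\bar N(w)$ tends to infinity with $w$. Filter $\bar N$ by the $A$-modules $\bigoplus_{w'\geq w}\bar N(w')$. The ring $A$ acts on the layers $\bar N(w)$ through $A\to\Sph$. By Lemma \ref{lem:fiber}, the induced filtration of $M_S/\bx=Y\otimes_A\bar N$ has layers
\[
(Y\otimes_A\Sph)\otimes\bar N(w)\simeq \THH(\F_p)\otimes \bar N(w).
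\]
These are even, and their homotopy groups are finite $p$-groups. The stages of the filtration become arbitrarily connective, so the same is true of $M_S/\bx$.
\end{proof}

Recall that an $A'$-module is $\bx$-complete if and only if its homotopy groups are derived $\bx$-complete \cite[\S 7.3.4]{SAG}. Complete modules are closed under limits, finite colimits and retracts.

\begin{lem}\label{lem:complete}
The $A'$-module $(M_S)^\wedge_p$ is $\bx$-complete.
\end{lem}

\begin{proof}
We first check that each $\pi_j(Y/p)$ is finitely generated over $\pi_0e$. The Whitehead filtration of $e$ induces a filtration of $Y$ whose stages become arbitrarily connective. The associated graded of $e$ is the free $\E_1$-algebra over $\pi_0e$ on $u$, so that of $Y$ is $\THH(\pi_0e)\otimes A_h$. The ring $\pi_0e$ is a noetherian, $F$-finite $\Z_{(p)}$-algebra. For such rings, Dundas and Morrow \cite{DM} prove that the mod $p$ homotopy groups of $\THH$ are finitely generated modules. As $A_h$ is connective of finite type, the claim follows from the spectral sequence of the filtration.

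The elements $\bx$ act on $\pi_*(Y/p)$ by $p,u_1,\dots,u_{h-1}$, and $\pi_0e$ is noetherian and complete for this ideal. Hence $Y/p$ is $\bx$-complete.

Next, for $i<h$ the spectra $A_i$, $N_i$ and $Q_i$ are finite cell $P_i$-modules, while $A_h$, $N_h$ and $Q_h$ are connective spectra of finite type. So all homotopy groups of $A$ and $N_S$ are finitely generated over the noetherian ring $\pi_0A=\Z[x_0,\dots,x_{h-1}]$. Thus $N_S$ is an almost perfect $A$-module \cite[Proposition 7.2.4.17]{HA}.

It follows that in any bounded range of degrees, $M_S/p$ agrees with $(Y/p)\otimes_AN'$ for some perfect $A$-module $N'$. The latter is $\bx$-complete, so $M_S/p$ is too. Taking extensions and a limit proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Let $M$ be an $\bx$-complete $A'$-module, and suppose that $M/x_i$ is even for some $i<h$. Then $x_i$ acts surjectively on the odd homotopy groups of $M$. These groups are derived $x_i$-complete, so they vanish.

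By Lemma \ref{lem:modx}, the spectrum $(M_S)^\wedge_p/\bx\simeq M_S/\bx$ is even. Using Lemma \ref{lem:complete} and the previous paragraph once for each variable, we find that $(M_S)^\wedge_p$ is even. The $p$-completion of the filtration in Construction \ref{cnstr:N} therefore proves the first assertion.

If a bounded below spectrum with circle action is even, then its homotopy fixed points are even, since the homotopy fixed point spectral sequence is concentrated in even degrees. So $(Y^\wedge_p)^{hS^1}\simeq (Y^{hS^1})^\wedge_p$ has a finite filtration by desuspensions of even spectra. It is $Z(n)$-acyclic for all $n$ by Lemma \ref{lem:even}. Proposition \ref{prop:trace} now gives $Z(n)\otimes K(E_h)=0$ for $n\geq 2$, and the case $n=1$ is Recollection \ref{rec:known}.
\end{proof}

\section{Complex cobordism}\label{sec:A}

In this section we prove Theorem \ref{thm:A}. The main point is the case of $K(MU)$.

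\begin{ntn}
Fix $n\geq 2$. Call an $\E_1$-ring $R$ \emph{good} if $Z(n)\otimes K(R)=0$. By Remark \ref{rmk:module}, every $\E_1$-algebra over a good $\E_\infty$-ring is good. Let $MUP=MU[x^{\pm1}]$, with $|x|=2$, denote periodic complex cobordism, the Thom spectrum over $\Z\times BU$.
\end{ntn}

We would like to deduce the result from Theorem \ref{thm:C} by mapping $E_h$ to $L_{K(h)}MUP$. There is no such map, because the formal group of the target is not constant on its height $h$ locus. As in \cite[\S 4]{Yuan}, we correct this by an \'etale extension. Here, however, we must descend a vanishing statement from the top of an infinite tower.

\subsection{Descent through \'etale towers}

\begin{lem}\label{lem:etale}
Let $R$ be an $\E_\infty$-ring such that $\pi_0R$ is $p$-adically complete. Let $R\to R^{(1)}\to R^{(2)}\to\cdots$ be a sequence of \'etale $R$-algebras with each $\pi_0R^{(j)}$ finite and faithfully flat over $\pi_0R$. If $R'=\colim_jR^{(j)}$ is good, then $R$ is good.
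\end{lem}

\begin{proof}
Let $r$, $r_j$ and $r'$ be the connective covers. We claim that $\TR(r)\to\TR(r_j)$ admits a retraction for each $j$.

Since $r_j$ is a finitely generated projective $r$-module, restriction of scalars is a $\Perf(r)$-linear functor $\Perf(r_j)\to\Perf(r)$. It induces a $\TR(r)$-linear transfer
\[
\tr\colon \TR(r_j)\to\TR(r),
\]
compatible with transfers on each $\TR^m$. On $\pi_0\TR^1=\pi_0\THH$, the transfer is the trace $\pi_0r_j\to\pi_0r$. This trace is surjective, because the extension is finite \'etale and faithfully flat.

The map $\pi_0\TR(r_j)\to\lim_mW_m(\pi_0r_j)$ is surjective by the Milnor sequence. So we may choose $\xi\in\pi_0\TR(r_j)$ whose image in $\pi_0r_j$ has trace $1$. The image of $\tr(\xi)$ in $W_m(\pi_0r)$ then has first coordinate $1$. Such an element is a unit: the kernel of $W_m(B)\to B$ is nilpotent whenever $p$ is nilpotent in $B$, and $W_m(\pi_0r)=\lim_kW_m(\pi_0r/p^k)$. Hence multiplication by $\tr(\xi)$ is an equivalence on each $\TR^m(r)$, and therefore on $\TR(r)$. By linearity, this map is the composite
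\[
\TR(r)\to\TR(r_j)\xrightarrow{\ \xi\ }\TR(r_j)\xrightarrow{\ \tr\ }\TR(r),
\]
which proves the claim.

It follows that the map
\[
\pi_*\big(Z(n)\otimes\TR(r)\big)\to \pi_*\big(Z(n)\otimes\colim_j\TR(r_j)\big)
\]
is injective. Now $\colim_j\TR(r_j)$ is a ring under $\colim_jK(r_j)\simeq K(r')$, and $K(r')$ is $Z(n)$-acyclic by Proposition \ref{prop:trace}. So the target vanishes. Thus $\TR(r)$ is $Z(n)$-acyclic, and a second use of Proposition \ref{prop:trace} shows that $R$ is good.
\end{proof}

To apply the lemma, we need two classical results on formal groups.

\begin{thm}[Lazard; see Lecture 14 of \cite{Chrom}]\label{thm:lazard}
Given two formal group laws of height exactly $h$ over a commutative ring $B$, the $B$-algebra classifying isomorphisms between them is the colimit of a sequence of injective finite \'etale maps $B\to B_1\to B_2\to\cdots$.
\end{thm}

\begin{thm}[Goerss--Hopkins--Miller, Lurie; Theorem 5.0.2 of \cite{Ell2}]\label{thm:GHM}
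Let $B$ be a $K(h)$-local, $2$-periodic, complex orientable $\E_\infty$-ring, and let $I_h=(p,v_1,\dots,v_{h-1})\subseteq\pi_0B$. An isomorphism over $\pi_0B/I_h$ between the formal group of $B$ and the formal group over $\F_p$ defining $E_h$ determines an $\E_\infty$-map $E_h\to B$.
\end{thm}

\begin{cnstr}\label{cnstr:tower}
For $h\geq 1$, let $R_h=L_{K(h)}MUP$. Its homotopy ring is obtained from $\pi_*MUP$ by inverting $v_h$ and completing at $I_h$ \cite{Hov}. Over $\pi_0R_h/I_h$, its formal group has height exactly $h$.

Apply Theorem \ref{thm:lazard} to this formal group and the one defining $E_h$. Since $\pi_0R_h$ is $I_h$-adically complete, the resulting tower lifts to a tower of finite \'etale, faithfully flat $\pi_0R_h$-algebras. By \cite[Theorem 7.5.0.6]{HA}, it lifts further to a tower of \'etale $\E_\infty$-algebras over $R_h$. Let $R_h'$ be the colimit.

The two formal groups are isomorphic over $\pi_0R'_h/I_h$, and hence over $\pi_0(L_{K(h)}R'_h)/I_h$. Theorem \ref{thm:GHM} gives an $\E_\infty$-map $E_h\to L_{K(h)}R'_h$. By Theorem \ref{thm:C}, the ring $L_{K(h)}R'_h$ is therefore good.
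\end{cnstr}

\subsection{Assembling two heights}

\begin{lem}\label{lem:glue}
Let $R$ be an $\E_\infty$-$MU$-algebra. If $L_{K(n-1)}R$ and $L_{K(n)}R$ are good, then $R$ is good.
\end{lem}

\begin{proof}
By Theorem \ref{thm:purity}(1) we may assume that $R$ is $p$-local. The kernel of $\Perf(R)\to\Perf(L^f_{n-1}R)$ is generated by $R\otimes V$, where $V$ has type $n$. So there is a fiber sequence
\[
K(R\otimes\End(V))\to K(R)\to K(L_{n-1}^fR).
\]
By Recollection \ref{rec:known}, both of the maps
\[
R\otimes\End(V)\to L_{K(n)}R\otimes \End(V),\qquad L_{n-1}^fR\to L_{K(n-1)}R
\]
are $T(n-1)\oplus T(n)$-equivalences. Indeed, the first is a $T(n)$-equivalence between $T(n-1)$-acyclic rings, and the second is a $T(n-1)$-equivalence between $T(n)$-acyclic rings. Their targets are good by hypothesis. By Theorem \ref{thm:purity}(1), the outer terms of the fiber sequence are $Z(n)$-acyclic.
\end{proof}

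The next lemma is a form of Bass's fundamental theorem.

\begin{lem}\label{lem:bass}
The spectrum $K(MU)$ is a retract of $\Sigma^{-1}K(MUP)$.
\end{lem}

\begin{proof}
Let $\mathcal{N}\subseteq\Perf(MU[x])$ be the thick subcategory generated by $MU[x]/x$. There is a fiber sequence
\[
\Sigma^{-1}K(MUP)\to K(\mathcal{N})\to K(MU[x]).
\]
The functor $\iota\colon\Perf(MU)\to\mathcal{N}$ given by $M\mapsto M\otimes_{MU}MU[x]/x$ has a left inverse, namely restriction of scalars. Viewed as a functor to $\Perf(MU[x])$, it is the cofiber of a natural map $\Sigma^2M[x]\to M[x]$. By additivity, it induces the null map on $K$-theory. So the split injection $K(\iota)$ factors through $\Sigma^{-1}K(MUP)$.
\end{proof}

\begin{prop}\label{prop:MU}
The spectrum $K(MU)$ satisfies the telescope conjecture at every height.
\end{prop}

\begin{proof}
Height $1$ is Recollection \ref{rec:known}, so fix $n\geq 2$. We show that several rings are good in turn.
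\begin{enumerate}
\item The ring $L_{K(n-1)}R'_{n-1}$ is good by Construction \ref{cnstr:tower}, and $L_{K(n)}R'_{n-1}=0$ because $R'_{n-1}$ is $L_{n-1}$-local. So $R'_{n-1}$ is good by Lemma \ref{lem:glue}, and $R_{n-1}$ is good by Lemma \ref{lem:etale}.
\item The ring $L_{K(n)}R'_n$ is good by Construction \ref{cnstr:tower}. The ring $L_{K(n-1)}R'_n$ is an algebra over $L_{K(n-1)}MUP=R_{n-1}$, so it is good by (1). The same two lemmas show that $R'_n$, and then $R_n$, is good.
\item By (1), (2) and Lemma \ref{lem:glue}, the ring $MUP$ is good. By Lemma \ref{lem:bass}, so is $MU$. \qedhere
\end{enumerate}
\end{proof}

\subsection{The case of a general oriented ring}

A complex orientation need not be an $\E_2$-map from $MU$. We get around this with a known splitting (compare \cite{HY}), whose proof we include.

\begin{lem}\label{lem:retract}
A complex orientable $\E_2$-ring $R$ is a retract of $R\otimes MU$ in $\E_1$-rings.
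\end{lem}

\begin{proof}
An orientation gives $\pi_*(R\otimes MU)\cong R_*[b_1,b_2,\dots]$. Each $b_i$ determines an $\E_1$-map to $R\otimes MU$ from the free $\E_1$-ring $\Sph[b_i]$. Being an $\E_2$-ring, $R\otimes MU$ is an associative algebra in $\E_1$-rings. We may therefore multiply these maps with $R\to R\otimes MU$ to obtain an $\E_1$-map
\[
\colim_k\ R\otimes\Sph[b_1]\otimes\cdots\otimes\Sph[b_k]\to R\otimes MU.
\]
It is an isomorphism on homotopy groups, and its source retracts onto $R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
The spectrum $K(R\otimes MU)$ is a $K(MU)$-module, so it is $Z(n)$-acyclic for all $n$ by Proposition \ref{prop:MU}. By Lemma \ref{lem:retract}, the same is true of $K(R)$. Since $R$ is an $\E_2$-ring, $K(R)$ is a ring and $K(\C)$ is a module over it. Remark \ref{rmk:module} and Lemma \ref{lem:test} complete the proof.
\end{proof}

\section{Descent along complex cobordism}\label{sec:B}

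We now prove Theorem \ref{thm:B}. Besides Theorem \ref{thm:A} and the augmentation of $\THH(MU)$, we use the following two results.

\begin{thm}[Clausen--Mathew--Morrow \cite{CMM}]\label{thm:CMM}
The functor $\TC/p$ preserves all colimits of connective cyclotomic spectra. In particular, for a connective spectrum $W$ and a connective cyclotomic spectrum $X$, the natural map $W\otimes\TC(X)/p\to\TC(W^{\triv}\otimes X)/p$ is an equivalence.
\end{thm}

\begin{thm}[Hopkins--Ravenel; Chapter 8 of \cite{Rav}]\label{thm:HR}
The spectrum $L_n\Sph$ lies in the thick tensor ideal generated by $E_n$, and hence in the one generated by $MU$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Each ring $R\otimes MU^{\otimes k+1}$ is an $MU$-algebra. By Theorem \ref{thm:A}, its $T(n)$-local $K$-theory is its $K(n)$-local $K$-theory. It therefore suffices to prove that
\[
L_{K(n)}K(R)\to\Tot\,L_{K(n)}K(R\otimes MU^{\otimes\bullet+1})
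\]
is an equivalence. By Theorem \ref{thm:purity}, we may assume that $R$ is connective and replace $K$ by $\TC$.

Let $X=\THH(R)$ and $H=\THH(MU)$. Let $I$ be the fiber of the unit $\Sph\to H$, which is a connective cyclotomic spectrum. The fiber of the map from $X$ to the partial totalization $\Tot_{s-1}(X\otimes H^{\otimes\bullet+1})$ is $X\otimes I^{\otimes s}$, and the transition maps are induced by $I\to\Sph$. Put $U_s=\TC(X\otimes I^{\otimes s})$. Since $\TC$ and $L_{K(n)}$ are exact, we must show that $\lim_sL_{K(n)}U_s=0$.

The augmentation $H\to MU^{\triv}$ makes $MU^{\triv}$ an $H$-module in spectra with circle action. So $MU^{\triv}\to MU^{\triv}\otimes H$ has an equivariant retraction, and the map $MU^{\triv}\otimes I\to MU^{\triv}$ is equivariantly null. Hence the transition maps in the tower
\[
\{MU^{\triv}\otimes X\otimes I^{\otimes s}\}_s
\]
become null after applying either $(-)^{hS^1}$ or $(-)^{tS^1}$. By the first sequence of Recollection \ref{rec:TC}, any composite of two transition maps becomes null after applying $\TC/p$. By Theorem \ref{thm:CMM}, this says that the maps
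\[
MU/p\otimes U_{s+2}\to MU/p\otimes U_s
\]
are null.

Consider the spectra $W$ for which there is an $m$ such that $W\otimes U_{s+m}\to W\otimes U_s$ is null for all $s$. They form a thick tensor ideal, and we have shown that it contains $MU/p$. By Theorem \ref{thm:HR} it contains $L_n\Sph/p$. It therefore contains $L_nV$, because the type $n$ complex $V$ is killed by a power of $p$. Thus
\[
V\otimes\lim_sL_{K(n)}U_s\simeq\lim_s\,(L_nV\otimes U_s)=0 .
\]
A $K(n)$-local spectrum that is $V$-acyclic vanishes, so we are done.
\end{proof}

\section{Examples and counterexamples}\label{sec:ex}

We first record some consequences of Theorem \ref{thm:A} for spectra that need not be orientable.

\begin{cor}
Let $B$ be a complex orientable $\E_\infty$-ring with any circle action by $\E_\infty$-maps. Then $B^{hS^1}$ and all of its modules satisfy the telescope conjecture at every height. This includes $B^{tS^1}$, $B^{hC_{p^k}}$ and $B^{tC_{p^k}}$.
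\end{cor}

\begin{proof}
Apply Remark \ref{rmk:module} to the ring map $K(B)\to B^{hS^1}$ of Recollection \ref{rec:aug}.
\end{proof}

The action is not required to preserve an orientation. For instance, the corollary applies to $B=\THH(MU)$.

\begin{exm}
Let $R\to R'$ be a map of $\E_\infty$-rings such that $R'$ is a perfect $R$-module and restriction of scalars $K_0(R')\to K_0(R)$ is rationally surjective. By \cite[Theorem 1.7]{CMNN1}, $L_{T(n)}K(R)$ is the totalization of $L_{T(n)}K(R'^{\otimes_R\bullet+1})$. If $R'$ is complex orientable, then each term is $K(n)$-local by Theorem \ref{thm:A}, and hence so is $L_{T(n)}K(R)$.

This applies whenever $R'$ is complex orientable and is, as an $R$-module, the tensor product of $R$ with a nonzero finite complex having only even cells. The map $ko\to ku$ is one example. So are the maps from $tmf$ to $tmf_1(3)$ at $p=2$ and to $tmf_1(2)$ at $p=3$ \cite{Mat}.
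\end{exm}

\begin{exm}
Let $k$ be a field of characteristic different from $p$ containing all $p$-power roots of unity. Then $L_{K(1)}K(k)$ is an $\E_\infty$-algebra over $KU_p$ by \cite[Theorem 1.4]{BCM}. Moreover, $K(k)$ is $T(i)$-acyclic for $i\geq 2$ by \cite{Mit}. Theorems \ref{thm:purity} and \ref{thm:A} show that the iterated $K$-theory $K(K(k))$ satisfies the telescope conjecture at every height. Its $T(2)$-localization is nonzero by \cite{Yuan}.
\end{exm}

Finally, the $\E_2$-structure in Theorem \ref{thm:A} is necessary.

\begin{prop}\label{prop:sharp}
For every prime $p$ and every $n\geq 2$, there is an $\E_1$-ring $D$ with an $\E_1$-map $MU\to D$ such that $K(D)$ does not satisfy the telescope conjecture at height $n$.
\end{prop}

\begin{proof}
Let $B=BP\langle n-1\rangle$ be as in Theorem \ref{thm:BHLS}, and let $\Psi$ generate the action. The ring $B^{h\Z}$ is the pullback of the two ring maps $(1,1),(1,\Psi)\colon B\to B\times B$. The main theorem of Land and Tamme \cite{LT} attaches to this square an $\E_1$-ring $D$, with two ring maps $B\to D$, such that
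\[
K(B^{h\Z})\simeq K(B)\times_{K(D)}K(B).
\]
Theorem \ref{thm:A} gives $Z(n)\otimes K(B)=0$. Hence $Z(n)\otimes K(D)\simeq\Sigma Z(n)\otimes K(B^{h\Z})$, which is nonzero by Theorem \ref{thm:BHLS}. The required map is the composite $MU\to B\to D$.
\end{proof}

\begin{thebibliography}{BMCSY}

\bibitem[ABM]{ABM} C. Ausoni, H. \"O. Bay{\i}nd{\i}r and T. Moulinos, \emph{Adjunction of roots, algebraic $K$-theory and chromatic redshift}, arXiv:2211.16929.

\bibitem[AK]{AK} G. Angelini-Knoll, \emph{Syntomic cohomology of truncated Brown--Peterson spectra}, arXiv:2602.14380.

\bibitem[AKHW]{AKHW} G. Angelini-Knoll, J. Hahn and D. Wilson, \emph{Algebraic $K$-theory of Morava $K$-theory}, arXiv:2410.07048.

\bibitem[BCM]{BCM} B. Bhatt, D. Clausen and A. Mathew, \emph{Remarks on $K(1)$-local $K$-theory}, Selecta Math. 26 (2020).

\bibitem[BGT]{BGT} A. Blumberg, D. Gepner and G. Tabuada, \emph{Uniqueness of the multiplicative cyclotomic trace}, Adv. Math. 260 (2014).

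\bibitem[BHLS]{BHLS} R. Burklund, J. Hahn, I. Levy and T. Schlank, \emph{$K$-theoretic counterexamples to Ravenel's telescope conjecture}, arXiv:2310.17459.

\bibitem[BMCSY]{BMCSY} S. Ben-Moshe, S. Carmeli, T. Schlank and L. Yanovski, \emph{Descent and cyclotomic redshift for chromatically localized algebraic $K$-theory}, J. Amer. Math. Soc. 38 (2025).

\bibitem[BMS]{BMS} B. Bhatt, M. Morrow and P. Scholze, \emph{Topological Hochschild homology and integral $p$-adic Hodge theory}, Publ. Math. IH\'ES 129 (2019).

\bibitem[CM]{CM} D. Clausen and A. Mathew, \emph{Hyperdescent and \'etale $K$-theory}, Invent. Math. 225 (2021).

\bibitem[CMM]{CMM} D. Clausen, A. Mathew and M. Morrow, \emph{$K$-theory and topological cyclic homology of henselian pairs}, J. Amer. Math. Soc. 34 (2021).

\bibitem[CMNN1]{CMNN1} D. Clausen, A. Mathew, N. Naumann and J. Noel, \emph{Descent in algebraic $K$-theory and a conjecture of Ausoni--Rognes}, J. Eur. Math. Soc. 22 (2020).

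\bibitem[CMNN2]{CMNN2} D. Clausen, A. Mathew, N. Naumann and J. Noel, \emph{Descent and vanishing in chromatic algebraic $K$-theory via group actions}, Ann. Sci. \'Ec. Norm. Sup\'er. 57 (2024).

\bibitem[DM]{DM} B. I. Dundas and M. Morrow, \emph{Finite generation and continuity of topological Hochschild and cyclic homology}, Ann. Sci. \'Ec. Norm. Sup\'er. 50 (2017).

\bibitem[DR]{DR} B. I. Dundas and J. Rognes, \emph{Cubical and cosimplicial descent}, J. Lond. Math. Soc. 98 (2018).

\bibitem[GH]{GH} T. Geisser and L. Hesselholt, \emph{Topological cyclic homology of schemes}, Proc. Sympos. Pure Math. 67 (1999).

\bibitem[HM]{HM} L. Hesselholt and I. Madsen, \emph{On the $K$-theory of finite algebras over Witt vectors of perfect fields}, Topology 36 (1997).

\bibitem[Hov]{Hov} M. Hovey, \emph{Bousfield localization functors and Hopkins' chromatic splitting conjecture}, Contemp. Math. 181 (1995).

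\bibitem[HRW]{HRW} J. Hahn, A. Raksit and D. Wilson, \emph{A motivic filtration on the topological cyclic homology of commutative ring spectra}, arXiv:2206.11208.

\bibitem[HW]{HW} J. Hahn and D. Wilson, \emph{Redshift and multiplication for truncated Brown--Peterson spectra}, Ann. of Math. 196 (2022).

\bibitem[HY]{HY} J. Hahn and A. Yuan, \emph{Exotic multiplications on periodic complex bordism}, J. Topol. 13 (2020).

\bibitem[KN]{KN} A. Krause and T. Nikolaus, \emph{B\"okstedt periodicity and quotients of DVRs}, Compos. Math. 158 (2022).

\bibitem[LMMT]{LMMT} M. Land, A. Mathew, L. Meier and G. Tamme, \emph{Purity in chromatically localized algebraic $K$-theory}, J. Amer. Math. Soc. 37 (2024).

\bibitem[LT]{LT} M. Land and G. Tamme, \emph{On the $K$-theory of pullbacks}, Ann. of Math. 190 (2019).

\bibitem[LW]{LW} R. Liu and G. Wang, \emph{Topological cyclic homology of local fields}, Invent. Math. 230 (2022).

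\bibitem[Lur1]{Chrom} J. Lurie, \emph{Chromatic homotopy theory}, lecture notes, 2010.

\bibitem[Lur2]{Rot} J. Lurie, \emph{Rotation invariance in algebraic $K$-theory}, 2015.

\bibitem[Lur3]{HA} J. Lurie, \emph{Higher Algebra}, 2017.

\bibitem[Lur4]{Ell2} J. Lurie, \emph{Elliptic cohomology II: Orientations}, 2018.

\bibitem[Lur5]{SAG} J. Lurie, \emph{Spectral Algebraic Geometry}, 2018.

\bibitem[Mah]{Mah} M. Mahowald, \emph{$bo$-resolutions}, Pacific J. Math. 92 (1981).

\bibitem[Mat]{Mat} A. Mathew, \emph{The homology of $tmf$}, Homology Homotopy Appl. 18 (2016).

\bibitem[Mil]{Mil} H. Miller, \emph{On relations between Adams spectral sequences, with an application to the stable homotopy of a Moore space}, J. Pure Appl. Algebra 20 (1981).

\bibitem[Mit]{Mit} S. Mitchell, \emph{The Morava $K$-theory of algebraic $K$-theory spectra}, $K$-Theory 3 (1990).

\bibitem[NS]{NS} T. Nikolaus and P. Scholze, \emph{On topological cyclic homology}, Acta Math. 221 (2018).

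\bibitem[Rav]{Rav} D. Ravenel, \emph{Nilpotence and periodicity in stable homotopy theory}, Ann. of Math. Studies 128 (1992).

\bibitem[Yua]{Yuan} A. Yuan, \emph{Examples of chromatic redshift in algebraic $K$-theory}, arXiv:2111.10837.

\end{thebibliography}

\end{document}
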